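\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ot}{\otimes}
\newcommand{\La}{\Lambda}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{An asymptotic Strong Maximal Rank theorem for syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
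We bound the failure of maximal rank for the higher syzygies of \emph{every} complete special linear series with small Brill--Noether number on a general curve. The bound is explicit, and it determines the Betti numbers up to a relative error that tends to zero with the distance from the expected end of the linear strand. In particular, the Minimal Syzygy Conjecture of Aprodu and Farkas holds in an asymptotic form for every speciality. The main step identifies the Koszul classes of a rational cuspidal curve with exterior products of abelian integrals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Brill--Noether theory tells us which linear series exist on a general curve. The Maximal Rank Conjecture, proved by Larson \cite{La}, tells us how many equations of each degree a general such series satisfies. Aprodu and Farkas \cite{AF} proposed two refinements. The \emph{Strong Maximal Rank Conjecture}, or SMRC, considers all linear series of small Brill--Noether number; Cotterill, Alonso Gonzalo and Zhang \cite{CAZ} studied its quadratic case and applied it to rank two bundles. The \emph{Minimal Syzygy Conjecture} replaces equations by syzygies of any order, and contains the generic Green conjecture as its case of speciality one. In this paper we make both refinements at once.

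\medskip
Let $L$ be a line bundle on a general complex curve $C$ of genus $g$, with $h^0(L)=r+1$ and $h^1(L)=s\ge 1$. Set
\[
\rho=g-s(r+1),\qquad p_0=\frac{r-2s}{s+1},\qquad b_{p,q}=\dim K_{p,q}(C,L).
\]
When $\rho\le r$, the difference $b_{p+1,1}-b_{p,2}$ depends only on these numbers (Lemma~\ref{lem:dual}). It equals
\begin{equation}\label{eq:chi}
\chi_p=(s+1)(p_0-p)\,\frac{r-1-p}{p+2}\binom rp-\rho\binom{r-1}{p}.
\end{equation}
\emph{Maximal rank in order $p$} means that one of $b_{p+1,1}$ and $b_{p,2}$ vanishes, so that $\chi_p$ determines both. For $p=0$, these two numbers are the dimensions of the kernel and cokernel of $\Sym^2H^0(L)\to H^0(L^{\ot2})$, the map studied in \cite{CAZ}.

\medskip
Our main result makes no generality assumption on $L$.

\begin{thm}[= Theorem~\ref{thm:main} and Corollary~\ref{cor:relative}]\label{thm:A}
For a general curve $C$, every $L$ as above, and every integer $0\le p\le p_0-2\rho$, we have
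\[
b_{p,2}\ \le\ \varepsilon_p:=\sum_{j=2}^{s}\binom sj\binom{r+1}{p+2-j}.
\]
If moreover $p<p_0$, then
\[
\chi_p\ \le\ b_{p+1,1}\ \le\ \Big(1+\frac{3}{2(p_0-p)}\Big)\chi_p .
\]
\end{thm}

The constant $3/2$ is independent of $g$, $r$ and $s$. When $\rho=0$, which is the setting of the Minimal Syzygy Conjecture, we control every order $p$.

\begin{thm}[= Corollary~\ref{cor:rho0}]\label{thm:B}
Suppose $\rho=0$ and $r\ge 2s$. For all $0\le p\le r-1$,
\[
\min\{b_{p+1,1},\,b_{p,2}\}\le\binom s2\binom{r+2s}{p}.
\]
Moreover, $b_{p+1,1}=0$ whenever $(s+1)(p+1)\ge r$.
\end{thm}

For $s=1$ the error terms vanish, and we recover Voisin's theorem \cite{V1,V2}. For $s\ge2$ they are positive, so our results fall short of the conjecture itself. The term $\varepsilon_p$ is exactly the value attained on the rational cuspidal curves to which we specialize. On such a curve abelian integrals are rational functions, and products of two or more of them give extra Koszul classes. The substance of our proof is that there are no other classes.

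\medskip
We borrow several ideas. Specialization to cuspidal rational curves is due to Eisenbud and Harris \cite{EH}. Aprodu, Farkas, Papadima, Raicu and Weyman \cite{AFPRW} combined it with Hermite reciprocity and a vanishing theorem on projective space to reprove the generic Green conjecture; see also Park \cite{Pa}. Section~\ref{sec:osc} extends that part of their work from tangent lines to osculating spaces of any order. Resolutions of exterior powers by symmetric powers are used in a similar way by Kemeny \cite{Ke}.

\subsection*{Roadmap}
Section~\ref{sec:not} fixes notation. Section~\ref{sec:osc} contains our main tool, Proposition~\ref{prop:rigid}, a rigidity statement for the osculating spaces of a rational normal curve. In Section~\ref{sec:msc} we recall the conjecture, express $b_{p,2}$ in terms of differential forms, and specialize to a cuspidal curve. In Section~\ref{sec:int} we use abelian integrals to relate an arbitrary limit series to a rational normal curve, and compute its Koszul classes. Section~\ref{sec:betti} derives the two theorems.

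\section{Notation related to linear series and syzygies}\label{sec:not}

\begin{nt}
We work over $\mathbb C$. Throughout, $s\ge1$, $t=s+1$, $n=p+2$ and $d=g+r-s$. We write $S^a=H^0(\PP^1,\cO(a))$ and $\Omega=\Omega_{\PP^1}$. Primes denote derivatives with respect to a local coordinate on $\PP^1$, taken in local trivializations.
\end{nt}

\begin{nt}
Let $V=H^0(C,L)$. For a line bundle $B$, the group $K_{p,q}(C,B,L)$ is the middle cohomology of the Koszul complex
\[
\La^{p+1}V\ot H^0(B\ot L^{q-1})\to\La^pV\ot H^0(B\ot L^q)\to\La^{p-1}V\ot H^0(B\ot L^{q+1}).
\]
We omit $B$ when it is trivial.
\end{nt}

\begin{nt}
For a linear series $(L,V)$, let $\ev$ denote the tautological section of $V^\vee\ot L$. If $V$ is base-point free, let $M_L$ denote the kernel of $V\ot\cO\to L$.
\end{nt}

\section{Osculating spaces of rational normal curves, and Hermite reciprocity}\label{sec:osc}

\subsection{A vector bundle on the space of binary forms}
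Let $n\ge2$, and let $\PP^n$ be the space of lines in $S^n$. For $0\ne P\in S^n$, consider the linear map
\[
S^{sn}\to S^{tn-2},\qquad f\mapsto Pf'-sP'f=P^{s+1}(f/P^s)'.
\]
Its kernel is spanned by $P^s$, whatever $P$ may be. We therefore have an exact sequence of vector bundles on $\PP^n$,
\begin{equation}\label{eq:Q}
0\to\cO(-s-1)\to S^{sn}\ot\cO(-1)\to S^{tn-2}\ot\cO\to\cQ\to0 .
\end{equation}
The bundle $\cQ$ has rank $n-1$ and determinant $\cO(s(n-1))$, so
\begin{equation}\label{eq:Qdual}
\cQ^\vee(-s-1)\cong(\La^{n-2}\cQ)(-sn-1).
\end{equation}

\begin{lem}\label{lem:van}
Write $\mathcal E=\La^{n-2}\cQ$.
\begin{enumerate}
\item If $k\ge s-2$, then $H^i(\mathcal E(k))=0$ for all $i>0$.
\item If $k<0$, then $H^0(\mathcal E(k))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cT$ be the kernel of $S^{tn-2}\ot\cO\to\cQ$. Then $\mathcal E$ has a left resolution whose $j$-th term is $\Sym^j\cT\ot\La^{n-2-j}S^{tn-2}$, for $0\le j\le n-2$. So $H^i(\mathcal E(k))$ vanishes provided that $H^{i+j}((\Sym^j\cT)(k))=0$ for all these $j$. By \eqref{eq:Q}, there are exact sequences
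\[
0\to\Sym^{j-1}S^{sn}\ot\cO(k-j-s)\to\Sym^jS^{sn}\ot\cO(k-j)\to(\Sym^j\cT)(k)\to0,
\]
in which the first term is zero when $j=0$.

If $k\ge s-2$, every line bundle here has degree at least $-n$, and hence has no higher cohomology. This gives (1). If $k<0$, then $H^j(\cO(k-j))=0$ because $j<n$, and $H^{j+1}(\cO(k-j-s))=0$ because $0<j+1<n$. This gives (2).
\end{proof}

\subsection{Horizontal sections}
Fix $N>s$ and let $Y=(S^N)^\vee$. Let $\gamma$ be the tautological section of $Y\ot\cO(N)$, which parametrizes the rational normal curve. Let $T_j\subset Y\ot\cO_{\PP^1}$ be the rank $j$ subbundle spanned by $\gamma,\gamma',\dots,\gamma^{(j-1)}$, and write $Y/T_j$ for the quotient bundle. Differentiation carries $T_s$ into $T_{s+1}\ot\Omega$, so it induces an operator
\[
\nabla:\La^n(Y/T_s)\to\La^n(Y/T_{s+1})\ot\Omega .
\]

\begin{defn}
A section of $\La^n(Y/T_s)$ is \emph{horizontal} if $\nabla$ kills it. Let $\Phi_n$ be the space of global horizontal sections. Constants define a map $c_n:\La^nY\to\Phi_n$.
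\end{defn}

\begin{prop}\label{prop:rigid}
Let $n\ge2$. We have
\begin{equation}\label{eq:Phi}
\dim\Phi_n=(sn+1)\binom{N-s+1}{n}-(tn-1)\binom{N-s}{n}+h^0(\PP^n,\mathcal E(N-tn)).
\end{equation}
If $N\ge tn+s-2$, then $c_n$ is an isomorphism.
\end{prop}

\begin{proof}
The dual of $Y/T_j$ is the bundle $M_j\subset S^N\ot\cO$ whose fiber at $x$ consists of the forms vanishing to order $j$ at $x$. For local sections $F$ of $\La^n(Y/T_s)$ and $m$ of $\La^nM_{s+1}$, we have
\[
d\langle F,m\rangle=\langle\nabla F,m\rangle+\langle F,dm\rangle .
\]
Exact forms have no residues. Serre duality therefore identifies $\Phi_n^\vee$ with the cokernel of the first map in the complex
\begin{equation}\label{eq:cx}
H^1(\La^nM_{s+1})\xrightarrow{\ d\ }H^1(\La^nM_s\ot\Omega)\to\La^nS^N\ot H^1(\Omega),
\end{equation}
and the second map induces $c_n^\vee$.

Now regard elements of $\La^nS^b$ as alternating polynomials in $y_1,\dots,y_n$, and divide them by the Vandermonde determinant. This gives the Hermite isomorphism $\La^nS^b\cong H^0(\PP^n,\cO(b-n+1))$, where a point of $\PP^n$ is written $P(x)=\prod(x-y_i)$. Set $a=N-n+1$. Then $\La^nM_j$ becomes the subsheaf
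\[
P(x)^j\cdot H^0(\PP^n,\cO(a-j))\ot\cO_{\PP^1}(-jn)\ \subset\ H^0(\PP^n,\cO(a))\ot\cO_{\PP^1},
\]
and $d(P^{s+1}h)=P^s\,(Ph'+(s+1)P'h)\,dx$. Under the residue pairing, the transpose of $h\mapsto Ph'+(s+1)P'h$ is $f\mapsto-(Pf'-sP'f)$.

It follows that, up to sign, \eqref{eq:cx} is the complex of global sections of the last three terms of
\[
0\to\mathcal E(N-tn)\to(S^{tn-2})^\vee\ot\cO(a-s-1)\to(S^{sn})^\vee\ot\cO(a-s)\to\cO(a)\to0 .
\]
This sequence is exact, being a twist of the dual of \eqref{eq:Q}; here we use \eqref{eq:Qdual} and $a-sn-1=N-tn$. So the kernel of $d$ in \eqref{eq:cx} is $H^0(\mathcal E(N-tn))$, and counting dimensions gives \eqref{eq:Phi}.

If $N-tn\ge s-2$, Lemma~\ref{lem:van}(1) shows that the sequence stays exact on global sections, since line bundles on $\PP^n$ have no $H^1$. Thus $c_n^\vee$ is an isomorphism.
\end{proof}

\section{The Minimal Syzygy Conjecture}\label{sec:msc}

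\subsection{The statement of the conjecture}

\begin{conj}[Aprodu--Farkas {\cite[Conjecture 5.8]{AF}}]
Let $C$ be a general curve of genus $g=s(r+1)$, and let $L\in W^r_{(s+1)r}(C)$. Then $K_{p,2}(C,L)=0$ for $0\le p\le p_0$.
\end{conj}

When $p_0$ is an integer, $\chi_{p_0}=0$. In that case the conjecture says that Farkas's virtual Koszul divisors \cite{F2} are actual divisors on $\mathcal M_g$.

\subsection{Some known cases}
\begin{enumerate}
\item The case $s=1$ is the generic Green conjecture, proved by Voisin \cite{V1,V2}.
\item Farkas proved the case $p=0$ in \cite{F2}. In \cite{F1} he verified the cases $(s,r)=(2,7)$ and $(2,10)$.
\item For $s=2$, the assertion already fails in order $p=0$ on hyperplane sections of $K3$ surfaces; see \cite{V0} and \cite{FP}. The term $\varepsilon_p$ extends this phenomenon to all $s$ and $p$, in the setting of cuspidal curves.
\end{enumerate}

\subsection{Koszul classes as differential forms}
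Hereafter we assume
\begin{equation}\label{eq:standing}
r\ge2s\qquad\text{and}\qquad 0\le\rho\le r .
\end{equation}
Both conditions hold under the hypotheses of either of our theorems. Let $C$ be Brill--Noether and Petri general, and let $L$ be any line bundle with $h^0(L)=r+1$ and $h^1(L)=s$. Since $\rho(g,r,d-1)=\rho-r-1<0$, the bundle $L$ is base-point free. Define
\[
Z_m(L)=\{\beta\in\La^mV^\vee\ot H^0(\omega_C)\mid \ev\wedge\beta=0\}.
\]

\begin{lem}\label{lem:dual}
We have $\dim Z_1(L)\ge s$. For $0\le p\le r-1$, we have
\[
b_{p,2}=\dim Z_n(L)-s\binom{r+1}{n-1}\qquad\text{and}\qquad b_{p+1,1}-b_{p,2}=\chi_p .
\]
\end{lem}

\begin{proof}
The map $a\mapsto a\cdot\ev$ embeds $H^0(\omega_C\ot L^{-1})$ in $Z_1(L)$.

Green's duality theorem \cite{Gr} gives $K_{p,2}(C,L)^\vee\cong K_{r-1-p,0}(C,\omega_C,L)$. Under $\La^{r-1-p}V\cong\La^nV^\vee$, the cycles for the latter group form $Z_n(L)$. The boundaries are the image of
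\[
\La^{r-p}V\ot H^0(\omega_C\ot L^{-1})\to\La^{r-1-p}V\ot V\ot H^0(\omega_C\ot L^{-1})\to\La^{r-1-p}V\ot H^0(\omega_C).
\]
The first arrow is injective, and so is the second by the Gieseker--Petri theorem. This proves the formula for $b_{p,2}$.

Next, $Z_n(L)=H^0(\La^{r-1-p}M_L\ot\omega_C)$ is dual to $H^1(\La^{p+1}M_L\ot L)$, while $b_{p+1,1}=h^0(\La^{p+1}M_L\ot L)-\binom{r+1}{n}$. Since $d=tr+\rho$, Riemann--Roch yields
\[
b_{p+1,1}-b_{p,2}=\binom r{n-1}(r+2-tn)-\rho\binom{r-1}{p}-\binom{r+1}{n}+s\binom{r+1}{n-1}.
\]
This simplifies to \eqref{eq:chi}. For later use, we note that it also equals
\begin{equation}\label{eq:chi2}
\chi_p=(tn-1)\binom rn-sn\binom{r+1}{n}+s\binom{r+1}{n-1}-\rho\binom{r-1}{p}.
\end{equation}
\end{proof}

\subsection{Specialization to a cuspidal curve}
Fix distinct points $P_1,\dots,P_g\in\PP^1$. Given a base-point free series $V$ on $\PP^1$, call $P_i$ \emph{ramified} if $\ev$ and $\ev'$ are proportional there. Let $\tau$ be the number of unramified $P_i$.

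\begin{defn}
Let $\cF_m(V)$ be the space of rational functions $F$ on $\PP^1$, with values in $\La^mV^\vee$, that have at most simple poles at the $P_i$, have no other poles, and satisfy $\ev\wedge dF=0$.
\end{defn}

\begin{prop}\label{prop:limit}
Suppose that a general curve of genus $g$ carries some $L$ as above with $\dim Z_n(L)\ge z$. Then there is a base-point free series $V\subset S^{d-\tau}$ of dimension $r+1$, with exactly $\tau$ unramified points among the $P_i$, such that
\[
\dim\cF_1(V)\ge r+1+s\qquad\text{and}\qquad\dim\cF_n(V)\ge\binom{r+1}{n}+z .
\]
\end{prop}

\begin{proof}
Let $C_0$ be the rational curve with ordinary cusps at the $P_i$. The smooth fibers of its versal deformation dominate $\mathcal M_g$. After a finite base change, we thus obtain a smoothing $\pi:\mathcal C\to\Delta$ of $C_0$ over a discrete valuation ring, whose generic fiber carries such an $L$. By properness of the compactified Jacobian \cite{AK}, $L$ extends to a flat family $\mathcal L$ of rank one torsion-free sheaves. The free module $\mathcal V=\pi_*\mathcal L$ reduces to a subspace $V\subset H^0(\mathcal L_0)$ of dimension $r+1$.

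The kernel of
\[
\ev\wedge-:\ \La^m\mathcal V^\vee\ot\pi_*\omega_\pi\to\La^{m+1}\mathcal V^\vee\ot\pi_*(\omega_\pi\ot\mathcal L)
\]
is saturated. It therefore reduces to a subspace of $\La^mV^\vee\ot H^0(\omega_{C_0})$ that has dimension $\dim Z_m(L)$ and is killed by $\ev\wedge-$. Now $H^0(\omega_{C_0})$ consists of the differentials of functions with at most simple poles at the $P_i$. Integrating, and adding the constants, gives the two inequalities.

It remains to find the degree of $V$ after pulling back to $\PP^1$ and removing base points. Each cusp where $\mathcal L_0$ is not locally free lowers the degree by one, and each base point lowers it by at least one. At every other cusp the series is ramified. So the degree is $d-\tau-\ell$ for some $\ell\ge0$. A ramified point has ramification weight at least $r$, and the Pl\"ucker formula gives
\[
(r+1)(d-\tau-\ell-r)\ge r(g-\tau),\qquad\text{that is,}\qquad\rho\ge\tau+(r+1)\ell .
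\]
Since $\rho\le r$, we have $\ell=0$.
\end{proof}

\section{Abelian integrals and Koszul classes on cuspidal curves}\label{sec:int}

In this section, $V\subset S^{d-\tau}$ is any series as in Proposition~\ref{prop:limit}. We place no further restriction on its ramification.

\subsection{An auxiliary rational curve}
Choose $\alpha_1,\dots,\alpha_s\in\cF_1(V)$ linearly independent modulo constants. These are our abelian integrals. Since $\ev\wedge d\alpha_j=0$, we may write
\[
\alpha_j'=\sigma^{-2}\,b_j\cdot\ev,\qquad b_j\in S^{e},\quad e=2g-2-d+\tau,
\]
where $\sigma\in S^g$ has divisor $\sum P_i$. The $b_j$ are linearly independent, so their Wronskian $w$ is nonzero.

Let $E=V^\vee\oplus\langle u_1,\dots,u_s\rangle$, where the $u_j$ are new symbols. For general $x$, let $\phi_x:E\to V^\vee$ be the map that is the identity on $V^\vee$ and sends $u_j$ to $\alpha_j(x)$. Its kernel has the basis $v_j(x)=u_j-\alpha_j(x)$. As in the classical method of variation of constants, set
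\[
\mu=\det\begin{pmatrix}
b_1&\cdots&b_s\\
\vdots&&\vdots\\
b_1^{(s-2)}&\cdots&b_s^{(s-2)}\\
v_1&\cdots&v_s
\end{pmatrix}=\sum_{j=1}^s m_jv_j .
\]
Up to sign, $m_j$ is the Wronskian of the $b_i$ with $i\ne j$, so it is a form of degree $(s-1)(e-s+2)$. When $s=1$, we have $\mu=v_1$.

\begin{lem}\label{lem:osc}
We have $\mu\wedge\mu'\wedge\dots\wedge\mu^{(s-1)}=\pm w^{s-1}\,v_1\wedge\dots\wedge v_s$. At a general point, $\mu,\dots,\mu^{(s)}$ span $\langle v_1,\dots,v_s,\ev\rangle$.
\end{lem}

\begin{proof}
The sum $\sum_jm_jb_j^{(l)}$ is zero for $l\le s-2$, and equals $w$ for $l=s-1$. Differentiating repeatedly, we obtain
\[
\sum_jm_j^{(i)}b_j^{(l)}=\begin{cases}0&\text{if }i+l\le s-2,\\(-1)^iw&\text{if }i+l=s-1.\end{cases}
\]
Taking determinants over $0\le i,l\le s-1$ gives $\det(m_j^{(i)})\cdot w=\pm w^s$. Since $v_j'=-\sigma^{-2}b_j\,\ev$, the identities with $l=0$ show that
\[
\mu^{(i)}=\sum_jm_j^{(i)}v_j\quad(i\le s-1),\qquad\mu^{(s)}=\sum_jm_j^{(s)}v_j\pm\sigma^{-2}w\cdot\ev .
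\]
Both claims follow.
\end{proof}

A linear change of the $\alpha_j$, with the same change of the $u_j$, multiplies $\mu$ and $w$ by a constant. So we may adapt our basis to any given point.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item At a ramified $P_i$, we have $\ord\mu\ge s-2$ and $\ord w\ge s-1$. In a suitable basis, $v_2,\dots,v_s$ are regular at $P_i$, and the residue of $v_1$ is a multiple of $\ev(P_i)$.
\item At an unramified $P_i$, we have $\ord\mu\ge2s-2$ and $\ord w\ge2s$, and all the $v_j$ are regular.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b$ lie in the span of the $b_j$, and write $\sigma^{-2}b=a_0z^{-2}+a_1z^{-1}+\cdots$ near $P_i$. The form $\sigma^{-2}b\cdot\ev\,dz$ is exact, so
\[
a_0\,\ev'(P_i)+a_1\,\ev(P_i)=0 .
\]
Hence $a_0=0$ forces $a_1=0$, and the corresponding integral is then regular at $P_i$. At an unramified point, $a_0=a_1=0$ always holds.

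Choose a basis with increasing vanishing orders at $P_i$. These orders are at least $(0,2,3,\dots,s)$ in the ramified case, and at least $(2,3,\dots,s+1)$ in the unramified case. Recall that $q$ functions with distinct orders $o_1,\dots,o_q$ have a Wronskian of order $\sum o_j-\binom q2$. This gives (2), as well as the assertions of (1) about $w$ and the $v_j$.

Finally, in the ramified case $\ord m_1\ge2s-2$, and $\ord m_j\ge s-2$ for $j\ge2$. As $v_1$ has at most a simple pole, $\ord\mu\ge\min\{2s-3,s-2\}=s-2$.
\end{proof}

Let $h$ be a rational form with order $s-2$ at each ramified $P_i$, order $2s-3$ at each unramified $P_i$, and no other zeros or poles. By Lemma~\ref{lem:local}, $\lambda=\mu/h$ is a regular section of $E\ot\cO(N)$. Since $e-s+2=g-r+\tau$, its degree is
\begin{equation}\label{eq:N}
N=(s-1)(g-r+\tau)-(s-2)(g-\tau)-(2s-3)\tau=r+s+\rho .
\end{equation}

In the notation of Section~\ref{sec:osc}, there is thus a linear map $\psi:Y\to E$ with $\psi(\gamma)=\lambda$. By Lemma~\ref{lem:osc}, at a general point $x$ it maps $T_s$ isomorphically onto $\ker\phi_x$, and $T_{s+1}$ onto $\ker\phi_x\oplus\langle\ev(x)\rangle$. The vectors $\ev(x)$ span $V^\vee$, so $\psi$ is surjective. By \eqref{eq:N}, its kernel $K$ has dimension $\rho$.

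Fix a generator $\kappa$ of $\La^\rho K$. For $\xi\in\La^mE$, choose a lift $\tilde\xi\in\La^mY$ and put $\xi^\sharp=\tilde\xi\wedge\kappa$. This does not depend on the lift. It identifies $\La^mE$ with the space of elements of $\La^{m+\rho}Y$ whose product with every vector of $K$ is zero.

\subsection{All classes are products of integrals}

\begin{prop}\label{prop:embed}
The assignment $F\mapsto F^\sharp \bmod T_s$ is an injection $\cF_n(V)\to\Phi_{n+\rho}$.
\end{prop}

\begin{proof}
Since $\ev\wedge dF=0$, the form $dF$ is divisible by $\ev$. At a general point $\ev$ lifts to $T_{s+1}$, so $dF^\sharp$ vanishes modulo $T_{s+1}$. Thus $F^\sharp\bmod T_s$ is a horizontal rational section.

Locally, multiplication by $\gamma\wedge\dots\wedge\gamma^{(s-1)}$ embeds $\La^{n+\rho}(Y/T_s)$ as a subbundle of $\La^{n+\rho+s}Y\ot\cO$. By Lemma~\ref{lem:osc}, the image of our section is
\begin{equation}\label{eq:reg}
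\pm\big(F\wedge\lambda\wedge\dots\wedge\lambda^{(s-1)}\big)^\sharp=\pm\,h^{-s}w^{s-1}\,\big(F\wedge v_1\wedge\dots\wedge v_s\big)^\sharp .
\end{equation}
This is nonzero when $F\neq0$, and it is regular away from the $P_i$. It remains to check regularity at each $P_i$.

By Lemma~\ref{lem:local}, the order of $h^{-s}w^{s-1}$ is at least $-s(s-2)+(s-1)^2=1$ at a ramified point, and at least $-s(2s-3)+2s(s-1)=s$ at an unramified point. So it suffices to show that $F\wedge v_1\wedge\dots\wedge v_s$ has at most a simple pole.

This is clear at an unramified point. At a ramified point, only $F$ and $v_1$ can have poles. The coefficient of the double pole of $F\wedge v_1$ is a multiple of $R\wedge\ev(P_i)$, where $R$ is the residue of $F$. The leading term of the equation $\ev\wedge dF=0$ says that this product is zero.
\end{proof}

\begin{thm}\label{thm:cusp}
Suppose $0\le p\le p_0-2\rho$. Substituting $\alpha_j$ for $u_j$ defines an isomorphism $\La^nE\to\cF_n(V)$. In particular,
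\[
\dim\cF_n(V)=\binom{r+s+1}{n}.
\]
\end{thm}

\begin{proof}
Each $d\alpha_j$ is a multiple of $\ev$, and each residue of $\alpha_j$ at $P_i$ is a multiple of $\ev(P_i)$. So substitution does map $\La^nE$ into $\cF_n(V)$.

The hypothesis reads $t(n+2\rho)\le r+2$. By \eqref{eq:N} and Proposition~\ref{prop:rigid}, the map $c_m$ is therefore an isomorphism for $2\le m\le n+2\rho$.

Let $F\in\cF_n(V)$. By Proposition~\ref{prop:embed}, there is a unique constant $\Xi\in\La^{n+\rho}Y$ with $F^\sharp\equiv\Xi \pmod{T_s}$. Suppose $\rho\ge1$, and let $y\in K$. Then $y\wedge\Xi\equiv y\wedge F^\sharp=0$. Since $c_{n+\rho+1}$ is injective, $y\wedge\Xi=0$. Hence $\Xi=\xi^\sharp$ for a unique $\xi\in\La^nE$, and this is trivially true when $\rho=0$ as well.

Finally, for any $\xi\in\La^nE$, the computation \eqref{eq:reg} shows that $(F-\xi)^\sharp\equiv0\pmod{T_s}$ is equivalent to $(F-\xi)\wedge v_1\wedge\dots\wedge v_s=0$. This in turn means that $F(x)=(\La^n\phi_x)(\xi)$. So $F$ comes from exactly one $\xi$.
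\end{proof}

\section{Betti numbers of linear series on a general curve}\label{sec:betti}

\begin{thm}\label{thm:main}
Let $C$ be general, and let $0\le p\le p_0-2\rho$. Every line bundle $L$ on $C$ with $h^0(L)=r+1$ and $h^1(L)=s$ satisfies $b_{p,2}\le\varepsilon_p$.
\end{thm}

\begin{proof}
The curves carrying a counterexample form a constructible subset of $\mathcal M_g$. Suppose it is dense. Lemma~\ref{lem:dual} and Proposition~\ref{prop:limit} then give a series $V$ with
\[
\dim\cF_n(V)>\binom{r+1}{n}+s\binom{r+1}{n-1}+\varepsilon_p=\binom{r+s+1}{n},
\]
where the equality is Vandermonde's identity. This contradicts Theorem~\ref{thm:cusp}.
\end{proof}

\begin{cor}\label{cor:relative}
If in addition $p<p_0$, then $0\le b_{p+1,1}-\chi_p\le\dfrac{3\chi_p}{2(p_0-p)}$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:dual} and Theorem~\ref{thm:main}, it suffices to bound $\varepsilon_p/\chi_p$. The number $\varepsilon_p$ counts the $n$-element subsets of a set of size $r+s+1$ that contain at least two of $s$ marked elements. Therefore
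\begin{equation}\label{eq:eps}
\varepsilon_p\le\binom s2\binom{r+s-1}{p}.
\end{equation}
Since $r-p\ge sp$, we have
\[
\binom{r+s-1}{p}=\binom rp\prod_{i=1}^{s-1}\Big(1+\frac{p}{r+i-p}\Big)\le\Big(1+\frac1s\Big)^{s-1}\binom rp<3\binom rp .
\]
On the other hand, $p<p_0$ implies $r-1-p\ge s(p+2)$, and $\rho\le(p_0-p)/2$ by hypothesis. So \eqref{eq:chi} gives
\[
\chi_p\ge\Big(s(s+1)-\frac12\Big)(p_0-p)\binom rp\ge s^2(p_0-p)\binom rp .
\]
The claim follows.
\end{proof}

\begin{cor}\label{cor:rho0}
Let $C$ be general, with $\rho=0$ and $r\ge2s$, and let $0\le p\le r-1$. Then $\min\{b_{p+1,1},b_{p,2}\}\le\binom s2\binom{r+2s}{p}$. Moreover, $b_{p+1,1}=0$ if $t(p+1)\ge r$.
\end{cor}

\begin{proof}
Set $k=r+s-tn$. Propositions~\ref{prop:limit} and~\ref{prop:embed} place no restriction on $n$. Together with Lemma~\ref{lem:dual}, they give
\[
b_{p,2}\le\dim\Phi_n-\binom{r+1}{n}-s\binom{r+1}{n-1}=h^0(\mathcal E(k))-\chi_p ,
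\]
where the equality follows from \eqref{eq:Phi} with $N=r+s$, and from \eqref{eq:chi2}. Thus $b_{p+1,1}\le h^0(\mathcal E(k))$. The inequality $t(p+1)\ge r$ means that $k<0$, so Lemma~\ref{lem:van}(2) proves the last assertion.

If $k\ge s-2$, then $p\le p_0$, and we conclude by Theorem~\ref{thm:main} and \eqref{eq:eps}.

Suppose finally that $0\le k<s-2$. Then $h^0(\mathcal E(k))\le h^0(\mathcal E(s-2))$. Put $r'=tn-2$, so that $r'\le r+s-2$, and apply Proposition~\ref{prop:rigid} with $N=r'+s$. By \eqref{eq:Phi} and \eqref{eq:chi2}, $h^0(\mathcal E(s-2))$ is the value of $\chi_p+\varepsilon_p$ with $r'$ in place of $r$. That value of $\chi_p$ is zero, and \eqref{eq:eps} bounds that value of $\varepsilon_p$ by $\binom s2\binom{r+2s-3}{p}$.
\end{proof}

\begin{ex}
Take $(g,r,d)=(309,102,408)$, so that $s=3$, $\rho=0$ and $p_0=24$. For $p=12$ we have $\chi_{12}>305\binom{102}{12}$ and $\varepsilon_{12}<3.55\binom{102}{12}$. Hence $b_{13,1}$ exceeds its conjectured value by less than $1.2\%$. Moreover, $b_{p,1}=0$ for all $p\ge26$, whereas maximal rank predicts vanishing for $p\ge25$.
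\end{ex}

\begin{rem}
Theorem~\ref{thm:cusp} is an equality, so semicontinuity from cuspidal curves cannot by itself improve on $\varepsilon_p$. It reduces the Minimal Syzygy Conjecture to showing that no nonzero combination of products involving two or more of the $\alpha_j$ survives as a Koszul class in a general smoothing. We have not proved this.
\end{rem}

\end{document}
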